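# Normalized Nash blowups resolve surface singularities in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every algebraic surface over a perfect field of characteristic $p>0$ becomes smooth after finitely many normalized Nash blowups. This extends the theorem of Hironaka and Spivakovsky to all characteristics, with no restriction on $p$ or on the singularities.

## 1. Introduction

The Nash blowup of a variety replaces each singular point by the limits of nearby tangent spaces. The normalized Nash blowup is the Nash blowup followed by normalization. The question whether iterating these operations resolves singularities goes back to Semple [Se] and Nash.

**Known results.** In characteristic zero, González-Sprinberg proved that normalized Nash blowups resolve normal toric surfaces and rational double points [GS1, GS2]. Spivakovsky [Sp], building on Hironaka [Hi], proved that they resolve all surfaces. Castillo, Duarte, Leyton-Álvarez and Liendo showed that they fail in every dimension $\ge4$ and every characteristic [CDLL1]; see also [LPR]. Without normalization there is a three-dimensional counterexample in characteristic zero [CDLL3].

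In characteristic $p$, normalization is needed even for curves [No]. Duarte and Núñez-Betancourt proved that the Nash blowup of a singular normal variety is never an isomorphism, and so reopened the question [DN]. Termination has since been proved for special toric classes:

- normal toric surfaces [DJN];
- 2-generic determinantal varieties [DDR];
- cones over smooth $G$-flat lattice polytopes [CDLL2].

These proofs show that the relevant combinatorics does not depend on $p$. The case of general normal surfaces is the two-dimensional part of open problem (C) in the introduction of [CDLL1]. We settle it.

**Theorem.** *Let $X_0$ be a reduced scheme of finite type and pure dimension two over a perfect field of characteristic $p>0$. Let $X_{n+1}$ be the normalized Nash blowup of $X_n$. Then $X_n$ is smooth for all large $n$.*

With [Sp] and [CDLL1], this answers the normalized Nash blowup question in every characteristic and in every dimension except three.

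**Method.** We first show that an infinite sequence of singular points would eventually dominate a smooth point. This is the analogue of Hironaka's step, and we prove it using Frobenius (§2). We then study base points of the ideal defining the Nash blowup, as Spivakovsky does with polar curves.

The difficulty in characteristic $p$ is that the expected leading term of $df\wedge dg$ vanishes whenever a determinant of exponents is divisible by $p$. Higher terms then take over, and they could create new branching in the resolution graph at every step. Our main technical result, Corollary 5.3, says that no branching is ever created at a satellite divisor. It rests on a lemma about lattice points in half-strips (§4). In §6 we use it to reduce the theorem to toric singularities.

**Results used.** We use the existence of resolutions of surfaces [Li2], Zariski's theory of complete ideals (recalled in §3), and the following two results over an algebraically closed field.

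- **(Chain)** A normal surface singularity whose minimal resolution has a linear chain of smooth rational curves as exceptional locus is étale locally toric [LN, §2].
- **(Toric)** Finitely many normalized Nash blowups resolve any normal toric surface in characteristic $p$ [DJN, Theorem 2.5].

**Conventions.** Nash blowups and normalization commute with étale maps and with algebraic extensions of a perfect ground field. So we work over an algebraically closed field $k$ of characteristic $p$, with an irreducible normal surface with function field $K$.

For a ring $B\subset K$ and a domain $O\supset B$, we write $O\,dB$ for the $O$-module generated by the forms $db$, $b\in B$. For a module $N$ of 1-forms, $\det N$ is the module generated by the wedge products of its elements. The Nash blowup of $\operatorname{Spec}B$ is the blowup of the rank one module $J(B)=\det(B\,dB)$.

## 2. Reaching a smooth point

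A *Nash chain* is an infinite sequence $R_0\subset R_1\subset\cdots$ of singular normal local rings of closed points of surfaces, in which $R_{n+1}$ is a local ring of the normalized Nash blowup of $\operatorname{Spec}R_n$. A normal surface has finitely many singular points. By König's lemma, the theorem therefore says that there is no Nash chain.

**Lemma 2.1.** *Let $(R_n)$ be a Nash chain, and let $Y\to\operatorname{Spec}R_0$ be projective and birational with $Y$ regular. Then $R_n$ dominates a point of $Y$ for large $n$.*

*Proof.* Suppose not. By Zariski's main theorem, the closed fibre of the graph of $\operatorname{Spec}R_n\dashrightarrow Y$ contains a curve. This curve maps onto an exceptional curve $E$ of $Y$, and the discrete valuation ring $O_{Y,E}$ dominates $R_n$. There are finitely many such curves, so one ring $O_{Y,E}$ dominates every $R_n$.

The modules $J(R_n)O_{Y,E}$ increase inside $\Omega^2_{Y,E}$, so they are constant for $n\ge n_0$. Choose $f,g$ in the maximal ideal of $R_{n_0}$ such that $df\wedge dg$ generates them. For $n\ge n_0$ the module $J(R_n)R_{n+1}$ is principal, and by domination $df\wedge dg$ generates it. Hence $\partial/\partial f$ and $\partial/\partial g$ map $R_n$ into $R_{n+1}$. They therefore preserve the normal local ring $R_\infty=\bigcup R_n$.

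Write $h\in R_\infty$ as $\sum_{0\le i,j<p}h_{ij}^pf^ig^j$ with $h_{ij}\in K$. Differentiating and using descending induction on $(i,j)$ gives $h_{ij}^p\in R_\infty$. Normality gives $h_{ij}\in R_\infty$. Iterating,
$$R_\infty=\sum_{0\le i,j<q}R_\infty^q\,f^ig^j\qquad\text{for every power }q\text{ of }p.$$

Since $K/k(f,g)$ is finite separable, there is a Taylor homomorphism $T:K\to K[[X,Y]]$ with $T(h)\equiv h \bmod (X,Y)$, $T(f)=f+X$ and $T(g)=g+Y$. As $T(h^q)\equiv h^q \bmod (X^q,Y^q)$, the displayed formula shows that $T(R_\infty)\subset R_\infty[[X,Y]]$.

Reducing coefficients modulo the maximal ideal gives a local homomorphism $R_{n_0}\to k[[X,Y]]$ with $f\mapsto X$ and $g\mapsto Y$. Thus the two-dimensional domain $\widehat R_{n_0}$ surjects onto $k[[X,Y]]$. So $R_{n_0}$ is regular, a contradiction. ∎

## 3. Modifications of a smooth point

### Points, divisors and models

Fix a smooth closed point $P_0$ of a model of $K$, with local ring $S$. Let $E_0$ be the exceptional curve of its blowup.

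A point infinitely near $P_0$ is *free* if it lies on one exceptional curve, and *satellite* if it lies on two. A *divisor* is the exceptional curve obtained by blowing up $P_0$ or an infinitely near point. We identify a divisor with its valuation. It is *satellite* if the point blown up is satellite. It *lies over* $P$ if the point blown up is $P$ or is infinitely near $P$. The *free points of a divisor* are the free points lying on it when it is created. A satellite divisor has exactly two non-free points.

We use the following consequences of Zariski's theory ([ZS, Appendix 5], [Li1]). Normal projective birational models over $\operatorname{Spec}S$ correspond to finite sets $H$ of divisors. The model $X_H$ has exceptional curves $H$, and it is the blowup of the product of the corresponding simple complete ideals. In particular:

- $X_{H\cup H'}$ is the closure of the generic point in $X_H\times_S X_{H'}$. So its local rings are localizations of the rings generated by local rings of $X_H$ and $X_{H'}$.
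- $O_P$ dominates a point of $X_H$ if and only if no member of $H$ lies over $P$.
- If $P$ is a free point of $v$, then $O_P$ is a local ring of $X_v:=X_{\{v\}}$.

### Initial forms

For a divisor $v$ and a finite set $H$, put $Z=X_{H\cup\{v\}}$ and
$$L_n^H=O_Z(-nv)/O_Z(-(n+1)v),\qquad L_n=L_n^{\emptyset}.$$
These are torsion-free sheaves of rank one on $v$. A function of value $n$ has an *initial form*, which is a rational section of $L_n$.

If $v\notin H$, let $B$ be the local ring of $X_H$ at the centre of $v$. Put $B_{\ge n}=\{b\in B:v(b)\ge n\}$.

**Lemma 3.1.** *The curve $v\subset Z$ is isomorphic to $\mathbb P^1$. For $n\ge0$ we have $L_n\subset L_n^H$ and $\deg L_n\ge-1$. If $v\notin H$, the map $B_{\ge n}\to H^0(L_n^H)$ is surjective.*

*Proof.* On $X_v$ we have $H^1(O)=0$, hence $H^1(O_v)=0$ and $v\cong\mathbb P^1$. Its strict transform in $Z$ maps isomorphically onto it, and $L_n\subset L_n^H$.

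The canonical divisor of $X_v$ is $\gamma v$ with $\gamma>0$. Apply $\mathcal Hom(-,\omega_{X_v})$ to the sequence defining $L_n$. Reflexive sheaves on a normal surface are Cohen–Macaulay, so we obtain
$$\mathcal Hom(L_n,\omega_v)=\mathcal Ext^1(L_n,\omega_{X_v})=L_{-\gamma-n-1}.$$
If $m,r>0$ and $rv$ is Cartier, there is a nonzero map $L_{-m}^{\otimes r}\to O(mrv)|_v$. Since $v^2<0$, this gives $\deg L_{-m}<0$. Therefore $H^1(L_n)=0$, that is, $\deg L_n\ge-1$.

It follows that $H^1(L_n^H)=0$ for all $n\ge0$. The theorem on formal functions gives $H^1(O_Z(-(n+1)v))=0$ over $\operatorname{Spec}B$, and this proves surjectivity. ∎

**Lemma 3.2.** *Suppose $H\ne\emptyset$ and each member of $H$ lies over a free point of $v$. Then there are an integer $l\ge0$ and one of these free points $y$ such that $B=S+B_{\ge l}$, and for every $n\ge l$ each global section of $L_n(y)$ lifts to $B_{\ge n}$.*

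*Proof.* The self-intersection of $v$ is smaller on $Z$ than on $X_v$, so $L_n^H\ne L_n$ for some $n\ge0$. Let $l$ be the least such $n$. Lemma 3.1, applied to $B$ and to $S$, gives $B=S+B_{\ge l}$.

Choose $y$ with $L_l(y)\subset L_l^H$. Some member of $H$ lies over $y$. Multiplying by a local equation of $v$ in $O_y$ gives $L_n(y)\subset L_n^H$ for all $n\ge l$. Now apply Lemma 3.1. ∎

**Lemma 3.3.** *Suppose $v\notin H$ and $\deg L_1^H\ge0$. Then $J(B)O_{Z,y}$ is principal at every point $y\in v$ where $Z$ is smooth.*

*Proof.* By Lemma 3.1, some $u\in B$ is a local equation of $v$ at $y$. Let $n>0$ be least with $\deg L_n^H\ge1$. Choose $g\in B$ of value $n$ whose initial form has a simple zero at $y$. Then $u$ and $w=g/u^n$ are regular parameters at $y$.

For $j<n$, the space $H^0(L_j^H)$ is spanned by $u^j$. Hence $B\subset k[u]+u^nO_{Z,y}$. So $J(B)O_{Z,y}$ is generated by $du\wedge dg=u^n\,du\wedge dw$. ∎

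### Monomial divisors

Let $P$ be a free point of a divisor $E'$. *Coordinates at $P$* are elements $u,w$ with $\widehat O_P=k[[u,w]]$ and $E'=\{u=0\}$.

Put $M=\mathbb Z^2$. For $m=(a,h)\in M$, write $x^m=u^aw^h$ and call $\operatorname{ht}m=h$ its *height*. For a positive rational number $s=i/d$ in lowest terms, let $v_s$ be the monomial divisor given by $v_s(a,h)=da+ih$. The toric description of point blowups gives the following facts.

- $v_1$ is the exceptional curve of $P$. The $v_s$ with $s<1$ are the satellite divisors for which $P$ is the last free point blown up. So every divisor other than $E_0$ is some $v_s$ with $s\le1$, for a unique $P$.
- $t_s=w^d/u^i$ is a coordinate on $v_s$. The free points are those with $t_s\in k^*$, together with $t_s=0$ if $s$ is an integer.
- On $X_{v_s}$, the divisor $v_{s'}$ has centre $t_s=0$ if $s'>s$, and $t_s=\infty$ if $s'<s$. The centre of $E'$ is $t_s=\infty$.
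- Functions on $X_{v_s}$ that are regular at $t_s=0$ expand as series supported on $\{h\ge0,\ v_s\ge0\}$. Those regular at $t_s=\infty$ expand as series supported on $\{a\ge0,\ v_s\ge0\}$.
- Each divisor over $P$ is *attached* to a unique slope $s$, meaning that it equals $v_s$ or lies over a point of $v_s$ with $t_s\in k^*$.

Let $\mu_n\in M$ be the unique exponent with $v_s(\mu_n)=n$ and $0\le\operatorname{ht}\mu_n<d$. Then $x^{\mu_n}$ generates $L_n$ on $v_s\setminus\{\infty\}$. Since $\deg L_n\ge-1$ for $n\ge0$,
$$\frac{x^{\mu_n}}{t_s-t_s(y)}\in H^0(L_n(y))\qquad\text{for every free point }y\text{ of }v_s. \tag{3.1}$$

## 4. A lattice lemma

Fix $s=i/d\le1$. Put $\nu=v_s$ and $t=t_s$, and call $\nu(m)$ the *level* of $m$. Let $\chi$ be a monomial of level one, with $\chi=u$ if $s=1$. The completed local ring at a free point $t=\tau$ of $v_s$ is $O=k[[\chi,t-\tau]]$. Put
$$\Omega=O\,\frac{d\chi}{\chi}\oplus O\,dt.$$
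We write $\operatorname{ord}$ for the $\chi$-adic order of a function or a form. The order of a set is the least order of its elements. An element of $O$ is *pure* if it is a unit times a power of $\chi$.

If $s<1$, every monomial of nonnegative level is pure. In that case we identify $\Omega$ with $O\otimes_{\mathbb Z}M$, so that $dx^m=x^m\otimes m$.

### Families

Let $s'=i'/d'\ne s$ be a positive slope, with $s'<1$ if $s=1$. Put $v=v_{s'}$ and fix $l\ge0$. Define
$$\begin{array}{lll}
\alpha=(-i',d'), & \Sigma=\{m: v(m)\ge l,\ 0\le \operatorname{ht}m\le d'-1\} & \text{if } s'<s\quad(\textit{outer}),\\[2pt]
\alpha=(i',-d'), & \Sigma=\{m: v(m)\ge l,\ -d'\le \operatorname{ht}m\le -1\} & \text{if } s'>s\quad(\textit{inner}).
\end{array}$$
The vector $\alpha$ is primitive, with $v(\alpha)=0$ and $\nu(\alpha)>0$. The half-strip $\Sigma$ has one point on each line $v=n$ with $n\ge l$.

Put $\Sigma^+=\Sigma+\mathbb Z_{\ge0}\alpha$. This is $\{v\ge l,\ \operatorname{ht}\ge0\}$ in the outer case and $\{v\ge l,\ \operatorname{ht}<0\}$ in the inner case. On $\Sigma^+$ we have
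$$\nu=\tfrac d{d'}\,v+d\,|s-s'|\,|\operatorname{ht}|.$$
So each level of $\Sigma^+$ is finite, and series supported on $\Sigma^+$ define elements of $O$. Moreover,
$$m\in\Sigma,\quad n\in\Sigma^+\setminus\Sigma,\quad v(n)\ge v(m)\quad\Longrightarrow\quad\nu(n)>\nu(m). \tag{4.1}$$

A *family of slope $s'$* is a $\chi$-adically closed $k$-vector space $V$ of series supported on $\Sigma^+$ with the following property. There is $\kappa\in k^*$ such that, for every $m\in\Sigma$, the space $V$ contains an element
$$z_m=\frac{x^m}{1-\kappa x^\alpha}+(\text{terms with larger }v).$$

By successive subtraction we may assume that $m$ is the only exponent of $z_m$ lying in $\Sigma$, and we always do so. By (4.1), $z_m$ is then $x^m$ plus terms of higher level.

Call a form *integrable* if it equals $h\,dg$ for some $g,h\in\operatorname{Frac}O$.

**Lemma 4.1.** *Let $s<1$. Let $V_j$ be finitely many families of distinct slopes, and let*
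$$N=N_0+\sum_j O\,dV_j,\qquad N_0=\mathfrak a_1\lambda_1+\mathfrak a_2\lambda_2,$$
*where $\lambda_1,\lambda_2$ is a basis of $M\otimes\mathbb F_p$ and $\mathfrak a_1,\mathfrak a_2$ are nonzero ideals of $O$. Suppose that each $\mathfrak a_e$ contains a pure element of order at most $\operatorname{ord}\mathfrak a_e+1$. Suppose also that one of them contains a pure element of order $\operatorname{ord}N_0$. Put $c=\operatorname{ord}N$. Then:*

1. *$N$ contains an integrable form $\theta\equiv f\lambda \bmod \chi^{c+1}\Omega$, with $f$ pure of order $c$ and $0\neq\lambda\in M\otimes k$.*
2. *$\det N$ contains a pure element of order at most $\operatorname{ord}\det N+1$.*

*Proof of (1).* We first claim that in any family $V$, some $dz_m$ has order $\operatorname{ord}dV$ and has a single term of that level.

For $m\in\Sigma$, put $n(m)=m$ if $m\notin pM$, and $n(m)=m+\alpha$ otherwise. The exponent $n(m)$ occurs in $dz_m$. Every exponent in $\Sigma^+\setminus pM$ has the form $n(m)+r\alpha$ with $r\ge0$. Among the $m$ minimizing $\nu(n(m))$, take the one with largest $v(m)$. This $m$ proves the claim.

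If $\operatorname{ord}N_0=c$, take $\theta=f\lambda_e$ with $f\in\mathfrak a_e$ pure of order $c$. Otherwise take a form $\theta=dz_m$ of order $c$ given by the claim.

*Proof of (2).* Complete $\lambda$ to a basis $\lambda,\lambda'$ of $M\otimes k$. Write each form as $\eta=A(\eta)\lambda+B(\eta)\lambda'$, and use the same notation for elements of $M$. Set
$$\varphi=\frac{B(\theta)}{A(\theta)}\in\chi O,\qquad \Delta=B-\varphi A,\qquad C=\operatorname{ord}\Delta(N),\qquad \Lambda=\{m\in M:B(m)=0\}.$$
The group $\Lambda$ is a proper subgroup of $M$. We have $\det N=A(\theta)\Delta(N)\,\lambda\wedge\lambda'$, and $A(\theta)$ is pure. So assume, for a contradiction, that
$$\Delta(N)\text{ has no pure element of order}\le C+1. \tag{4.2}$$
Below, a subscript $j$ refers to the family $V_j$. Thus $s_j$ is its slope, $v_j$ is the corresponding valuation, and so on.

**Step 1.** *Every $m\in\Sigma_j$ of level at most $C+1$ lies in $\Lambda$. Distinct points of $\Sigma_j$ of level at most $C$ have distinct levels.*

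If $m\notin\Lambda$, then $\Delta(dz_m)$ is pure of order $\nu(m)$. This proves the first assertion.

Suppose $\Sigma_j$ has two points of level $b\le C$. By convexity it has two adjacent lattice points $m,m'$ of that level. Translate the segment $[m,m']$ by $(1/d,0)$. The translate stays in the real half-strip and has level $b+1$, so it contains a point $m''\in\Sigma_j$. The vectors $m'-m$ and $m''-m$ generate $M$ and lie in $\Lambda$, which is impossible.

**Step 2: active families.** Let $m_j\in\Sigma_j$ have least level. Put $b_j=\nu(m_j)$ and $a_j=\nu(\alpha_j)$. Call $V_j$ *active* if $\alpha_j\notin\Lambda$ and $b_j+a_j\le C$. By Step 1,
$$\operatorname{ord}B(dV_j)>C\qquad\text{if }V_j\text{ is not active}. \tag{4.3}$$

Suppose $V_j$ is active. By Step 1, $m_j+\alpha_j$ is the unique point of least level in $\Sigma_j^+\setminus\Sigma_j$. So $B(dz_{m_j})$ is pure of order $b_j+a_j$. If $m_j\in pM$, then $\varphi A(dz_{m_j})$ has larger order, contradicting (4.2). Hence $A(m_j)\ne0$, and $A(dz_{m_j})$ is pure of order $b_j\ge c$. By (4.2) again, $\operatorname{ord}\varphi\le a_j$. Therefore $\operatorname{ord}B(\theta)\le C$.

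Suppose no family is active. Then $\operatorname{ord}B(\theta)>C$, so $\varphi A(N)$ has order greater than $C$. By (4.3), $C=\operatorname{ord}\mathfrak a_e$ for some $e$ with $B(\lambda_e)\ne0$. Then $\Delta(N)\supset\mathfrak a_e$, contradicting (4.2).

So some family is active, and $\operatorname{ord}B(\theta)\le C$. By (4.3), $\theta$ comes from an active family, say $V_1$. Since $c\le b_1$, we have $\theta=dz_{m_1}$. Thus $\varphi$ is pure of order $a_1$.

**Step 3.** *There is only one active family.*

Suppose $V_2$ is also active. If $a_1\ne a_2$, then $\Delta(dz_{m_2})$ is pure of order $b_2+\min(a_1,a_2)\le C$. So $a_1=a_2$. The rest of this step is symmetric in the two indices.

The point $m_2+\alpha_1$ has level $b_2+a_2\le C$. It is not in $\Lambda$, and it differs from $m_2+\alpha_2$. By Steps 1 and 2, and by symmetry,
$$m_2+\alpha_1\notin\Sigma_2^+\cup\Sigma_1,\qquad m_1+\alpha_2\notin\Sigma_1^+\cup\Sigma_2. \tag{4.4}$$

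Suppose the two slopes lie on the same side of $s$, with $s_2$ nearer to $s$. Then $v_2(\alpha_1)>0$, so $m_2+\alpha_1\in\Sigma_2^+$. This contradicts (4.4).

Suppose instead that $s_1<s<s_2$. Then $v_2(\alpha_1)>0$ and $v_1(\alpha_2)>0$. So (4.4) forces
$$\operatorname{ht}(m_2+\alpha_1)\ge0,\qquad \operatorname{ht}(m_1+\alpha_2)<0.$$
These heights then lie in the ranges defining $\Sigma_1$ and $\Sigma_2$ respectively. By (4.4) again, $v_1(m_2)<v_1(m_1)$ and $v_2(m_1)<v_2(m_2)$. Writing $m_1-m_2=(a,h)$, we get $a+s_1h>0>a+s_2h$. This is impossible, because $h>0$.

**Step 4.** *The order $C$ is attained on $dV_1$.*

Each $\Delta(\lambda_e)$ is a unit or a nonzero constant times $\varphi$, so it is pure. By the hypothesis on $\mathfrak a_e$ and (4.2), the order $C$ is not attained on $N_0$.

Suppose it is attained on $dV_j$ with $V_j$ not active. By (4.3), $\operatorname{ord}dV_j=C-a_1$. The claim in the proof of (1) gives $dz_m$ with $A(dz_m)$ pure of this order. Then $\Delta(dz_m)$ is pure of order $C$, contradicting (4.2).

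**Step 5.** Drop the index $1$, and write $m=m_1$ and $\xi=x^\alpha$. Let $m'\in\Sigma\setminus\{m\}$ have least level $b'$. Then $b'>b$ by Step 1. Put $r=b'+a$.

We have $z_m\equiv x^m/(1-\kappa\xi) \bmod \chi^r$. Hence $\varphi$ is congruent modulo $\chi^{r-b}$ to a power series in $\xi$. Its leading term is $\kappa B(\alpha)A(m)^{-1}\xi$.

*Case $C<r$.* Let $z\in V$. The terms of $z$ off the line $m+\mathbb Z\alpha$ contribute nothing to $\Delta(dz)$ modulo $\chi^{C+1}$. Indeed, those of level at most $C$ lie in $\Sigma\cap\Lambda$, and all of them have order at least $r$ after multiplication by $\varphi$. So
$$\Delta(dz)\equiv x^mG(\xi)\bmod\chi^{C+1}$$
for a power series $G$. If $\Delta(dz)$ has order $C$, it is therefore pure. By Step 4 this contradicts (4.2).

*Case $C\ge r$.* By Step 1,
$$z_{m'}\equiv x^{m'}+\kappa x^{m'+\alpha}+z^\circ\bmod\chi^{r+1},\qquad z^\circ\in x^m\xi\,k[[\xi]].$$
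Hence, for a power series $G$ that is zero if $z^\circ=0$,
$$\Delta(dz_{m'})\equiv\kappa B(\alpha)\Big(1-\frac{A(m')}{A(m)}\Big)x^{m'+\alpha}+x^mG(\xi)\bmod\chi^{r+1}.$$
The vector $m'-m$ is primitive, by convexity of $\Sigma$ and the choice of $m'$. Since $B(m'-m)=0$, we get $A(m')\ne A(m)$. So the first summand is pure of order $r$.

If $v(m')>v(m)$, then $z^\circ=0$. If $v(m')<v(m)$, then (4.1) gives $b<b'<b+a$, so $x^mG(\xi)$ has no term of level $r$. In both cases $\Delta(dz_{m'})$ is pure of order at most $r\le C$. This contradicts (4.2). ∎

## 5. Differentials at free points

Let $P$ be a free point of $E'$, with coordinates $u,w$. Let $\mathfrak b\subset k[[u,w]]$ be a nonzero ideal, and let $n$ be largest with $\mathfrak b\subset(u^n)$. Call $\mathfrak b$ *tame* if it contains $u^nh$ or $u^{n+1}h$ for some $h$ such that $h(0,w)$ vanishes to order at most one.

Tameness does not depend on the coordinates, and a finite sum of tame ideals is tame. We apply the term to modules of 2-forms by dividing by $du\wedge dw/u$.

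Call a module $N$ of 1-forms at $P$ *split* if, in suitable coordinates, it has one of the following forms with $\mathfrak b$ tame:
$$\begin{array}{lll}
\text{(I)} & N=(u^c)\dfrac{du}u\ \oplus\ \mathfrak b\,dw, & u\mathfrak b\subset(u^c);\\[8pt]
\text{(II)} & N=(u^c)\Big(dw+\rho w\dfrac{du}u\Big)\ \oplus\ \mathfrak b\,\dfrac{du}u, & \mathfrak b\subset(u^c),\ \rho\in\mathbb F_p.
\end{array}$$
If $\rho\ne0$, we also require the following condition on $E'$ for every $e\ge0$:
$$u^e/w\text{ is the expansion at }P\text{ of a global section of }L_e(P). \tag{5.1}$$

In the other cases we can arrange (5.1) for any one given $e$. Indeed, $\deg L_e(P)\ge0$, so $L_e(P)$ has a section with a pole at $P$. It suffices to multiply $w$ by a unit of $k[[w]]$. This preserves the form of $N$ and all the divisors $v_s$.

We need a classical normal form for $p$-closed vector fields (compare [RS]).

**Lemma 5.1.** *Let $\omega=dy+F\,dx$ be integrable, with $F\in k[[x,y]]$. Then $\omega$ is a unit times $d\tilde y$ for some $\tilde y\equiv y\bmod x$. If $y$ divides $F$, then $\tilde y$ can be taken to be a unit times $y$.*

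*Proof.* Write $\omega=h\,dg$ and put $\delta=\partial_x-F\partial_y$. The derivation $\delta^p$ kills $x$ and $g$, and $dx\wedge dg\ne0$. So $\delta^p=0$. Therefore
$$\tilde y=\sum_{j<p}\frac{(-x)^j}{j!}\,\delta^j(y)$$
is killed by $\delta$, which gives the first assertion. If $y$ divides $F$, then $\delta$ preserves the ideal $(y)$, which gives the second. ∎

Suppose no member of $H$ lies over the free point $Q$. Let $B$ be the local ring of $X_H$ dominated by $O_Q$, and put $N_H(Q)=\widehat O_Q\,dB$. The description of $X_{H\cup H'}$ in §3 gives
$$N_{H\cup H'}(Q)=N_H(Q)+N_{H'}(Q).$$

**Proposition 5.2.** *Let $E_0\in H$. Let $Q$ be a free point of a divisor $E$, and suppose no member of $H$ lies over $Q$.*

1. *$N_H(Q)$ is split.*
2. *Suppose also that $E$ is satellite, $E\notin H$, and no member of $H$ lies over any free point of $E$. Then $\det N_H(Q)$ contains a pure element of order at most $\operatorname{ord}\det N_H(Q)+1$.*

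*Proof.* We use induction on the number of blowups leading to $Q$. If $E\in H$, then $N_H(Q)$ consists of all regular 1-forms. It has type (I) with $c=1$ and $\mathfrak b=(1)$.

Otherwise $E\neq E_0$, so $E=v_s$ with $s=i/d\le1$, for a free point $P$ of a divisor $E'$. Partition $H$ into three sets:

- $H_0$, the members not lying over $P$;
- $H_E$, the members lying over free points of $E$;
- $H_1$, the remaining members.

By induction $N_{H_0}(P)$ is split. Choose coordinates at $P$ accordingly, and use the notation of §4 at $Q$. Put
$$N_0=O\cdot N_{H_0}(P),\qquad N'=N_{H_0\cup H_1}(Q).$$
Note that $dS\subset N_0$.

**Step 1.** *There are families $V_j$ of distinct slopes with $N'=N_0+\sum O\,dV_j$.*

Group the members of $H_1$ by the slope $s'$ to which they are attached. Here $s'\ne s$, and $s'<1$ if $s=1$. Fix one group $H'$ and put $v=v_{s'}$. Let $B$ be the local ring of $X_{H'}$ dominated by $O_Q$, and let $B_{\ge n}=\{b\in B:v(b)\ge n\}$. Elements of $B$ are regular on $X_v$ at $t_{s'}=0$ if $s'<s$, and at $t_{s'}=\infty$ if $s'>s$.

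There are $l\ge0$ and $\tau'\in k^*$ such that $B=S+B_{\ge l}$, and such that $x^{\mu_n}/(t_{s'}-\tau')$ lifts to $B_{\ge n}$ for all $n\ge l$. If $v\notin H'$, this follows from Lemma 3.2 and (3.1). If $v\in H'$, then $B$ is the local ring of $X_v$ at $0$ or $\infty$, and we take $l=0$ and $\tau'=1$.

If $s'<s$, expand these sections in powers of $t_{s'}$. This shows that the closure of $B_{\ge l}$ is an outer family.

If $s'>s$, expand them in powers of $t_{s'}^{-1}$. Write $b^-$ for the part of $b$ of negative height. The closure of $\{b^-:b\in B_{\ge l}\}$ is an inner family.

Let $V_j$ be the resulting families, and put $N''=N_0+\sum O\,dV_j$. If none is inner, then $N'=N''$. Otherwise we must show that replacing $b$ by $b^-$ does not change the module.

Let $e$ be least such that $(e,-1)$ lies in some inner $\Sigma_j$. All terms of all the $b^-$ have $u$-exponent at least $e$. Arrange (5.1) for this $e$, and define the families using the new coordinates. The sets $\Sigma_j$ do not change.

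Let $B$ belong to an inner slope. The initial form along $E'$ of an element of $B$ of value $n$ is a section of the sheaf $L_n$ on $E'$, regular away from $P$. If it is also regular at $P$, it lifts to $S$ by Lemma 3.1. Subtracting such lifts successively gives
$$b\in S+b^-+u^e\widehat O_P\qquad(b\in B_{\ge l}).$$
There are two cases.

- Suppose $(e,-2)$ lies in some $\Sigma_j^+$. Then it lies in $\Sigma_j$. Otherwise $s_j$ would be an integer and $(e-s_j,-1)$ would lie in $\Sigma_j$, contradicting the choice of $e$. Put $e'=e$, and use the basis $(e,-1),(e,-2)$ of $M$.
- Suppose not. Then the part of $b^-$ with $u$-exponent $e$ is a constant times $u^e/w$. By (5.1) we can subtract one more element of $S$. Put $e'=e+1$, and use the basis $(e,-1),(e+1,-1)$.

In both cases $b\in S+b^-+u^{e'}\widehat O_P$, and $\bigcup\Sigma_j$ contains a basis of $M$ with levels less than $D:=\nu(u^{e'})$. The two corresponding forms $dz_m$ show that $\chi^{D-1}\Omega\subset N''$. Hence $db-db^-\in N_0+\chi N''$. It follows that $N'\subset N''\subset N'+\chi N''$. Nakayama's lemma gives $N'=N''$.

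**Step 2.** *The module $\det N'$ is tame, and $N'$ contains a form $\theta$ of order $c'=\operatorname{ord}N'$ of the following kind.*

- *If $s<1$, then $\theta$ is as in Lemma 4.1(1).*
- *If $s=1$, then $\theta=u^{c'}\vartheta$, where $\vartheta$ is $du/u$ or $dt+\rho' t\,du/u$ with $\rho'\in\mathbb F_p$.*

Let $c$ and $\mathfrak b$ be the data of $N_{H_0}(P)$. Let $n$ and $h$ be as in the definition of tameness of $\mathfrak b$.

*Case $s<1$.* We check the hypotheses of Lemma 4.1. In type (I), take $\mathfrak a_1=(u^c)$ and $\mathfrak a_2=w\mathfrak bO$. In type (II), take $\mathfrak a_1=(u^cw)$ and $\mathfrak a_2=\mathfrak bO$. The hypotheses are clear if $\mathfrak b$ has a pure element of least level.

Otherwise an element of $u^{-n}\mathfrak b$ of least level has two monomials of that level. One of them is divisible by $w^d$, so $\operatorname{ord}\mathfrak bO\ge dn+di$. Since $i<d$, the element $h$ is pure in $O$ of order $0$ or $i$. So $u^{n+1}h\in\mathfrak b$ is pure, of order at most
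$$dn+d+i\le dn+di+1.$$
Moreover $n\ge c-1$ in type (I), and $n\ge c$ in type (II). Hence $\operatorname{ord}\mathfrak a_1\le\operatorname{ord}\mathfrak a_2$.

So Lemma 4.1 applies, and it gives Step 2. It also gives assertion (2) of the proposition, since in that situation $H_E=\emptyset$.

*Case $s=1$.* Here $w=ut$. Let $V$ be one of the families; it is outer with $d'\ge2$. Let $n_1$ be least with $(n_1,0)\in\Sigma$, and let $n_2$ be least with $(n_2-1,1)\in\Sigma$. Then $n_2\in\{n_1,n_1+1\}$ and $V\subset ku^{n_1}+u^{n_2}O$. Also $V$ has elements with leading terms $u^{n_1}$, $u^{n_1+1}$ and $u^{n_2}t$. By Nakayama's lemma,
$$O\,dV=(u^{n_3})\frac{du}u\oplus(u^{n_2})\,dt,$$
where $n_3$ is the least integer $\ge n_1$ prime to $p$.

According to its type, $N_0$ equals
$$(u^c)\frac{du}u\oplus u\mathfrak bO\,dt\qquad\text{or}\qquad(u^{c+1})\Big(dt+(\rho+1)t\frac{du}u\Big)\oplus\mathfrak bO\,\frac{du}u .$$
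The second summand has order at least that of the first, except in type (II) with $\mathfrak b=(u^c)$. In every case, $\operatorname{ord}N'$ is attained by a form $\theta$ of the stated kind.

The ideal $\mathfrak bO$ is tame. This is clear if $\mathfrak b=(u^n)$. Otherwise $\operatorname{ord}\mathfrak bO\ge n+1$, while $u^{n+1}h$ has order at most $n+2$ and its leading coefficient has degree at most one in $t$.

Taking wedge products of the summands above expresses $\det N'$ as a sum of ideals of the forms $(u^j)$, $(u^jt)$ and $u^j\mathfrak bO$. So $\det N'$ is tame.

**Step 3.** *The module $\det N$ is tame, where $N=N_H(Q)$.*

If $H_E=\emptyset$, then $N=N'$, and we put $l=\infty$. Otherwise Lemma 3.2 and (3.1) give $N=N'+O\,dU$, where $U\subset\chi^lO$. For each $n\ge l$, the set $U$ contains an element $\zeta_n$ with initial form
$$\frac{\chi^nt^{\varepsilon_n}}{t-\tau'}.$$
Here $t=\tau'$ is a free point of $E$ other than $Q$, and $\varepsilon_n\in\mathbb Z$ is zero if $s=1$.

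The module $\det N$ is the sum of $\det N'$, $N'\wedge dU$ and $O\,dU\wedge dU$. We show that the last two are tame.

The module $O\,dU\wedge dU$ has order at least $2l$. The coefficient of $\chi^{2l+1}$ in $d\zeta_l\wedge d\zeta_{l+1}$ is a unit times
$$\frac{l\varepsilon_{l+1}-(l+1)\varepsilon_l}{t}+\frac1{t-\tau'}.$$
This vanishes to order at most one at $Q$.

The module $N'\wedge dU$ has order at least $c'+l$. Up to a unit, the coefficient of $\chi^{c'+n}$ in $\theta\wedge d\zeta_n$ is
$$\begin{array}{ll}
\gamma_1\big(\varepsilon_n(t-\tau')-t\big)-n\gamma_2(t-\tau') & \text{if } s<1\text{ and }\lambda=\gamma_1\,d\chi/\chi+\gamma_2\,dt/t,\\[2pt]
1 & \text{if } s=1\text{ and }\vartheta=du/u,\\[2pt]
n(t-\tau')+\rho' t & \text{if } s=1\text{ and }\vartheta=dt+\rho' t\,du/u.
\end{array}$$
Each of these polynomials has degree at most one, and is nonzero for $n=l$ or $n=l+1$. This proves Step 3.

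**Step 4.** *$N$ is split.*

It suffices to find a decomposition (I) or (II), since Step 3 then shows that its ideal $\mathfrak b$ is tame.

Suppose $l<c'$. Let $n$ be the least integer $\ge l$ prime to $p$. By Lemma 5.1, after multiplying $\chi$ by a unit, $d\zeta_n$ is a unit times $\chi^n\,d\chi/\chi$. In every element of $N$, the coefficient of $d\chi/\chi$ is divisible by $\chi^n$. When $n=l+1$, this holds because $p\mid l$ and $c'\ge l+1$. Since $N\subset\chi^l\Omega$, the module $N$ has type (I).

Suppose $c'\le l$, so that $N\subset\chi^{c'}\Omega$. There are three possibilities.

- The coefficient of $d\chi/\chi$ in $\theta/\chi^{c'}$ is a unit. Then Lemma 5.1 gives type (I).
- It is not a unit, and $s<1$. Then $\gamma_1=0$, and $\theta/\chi^{c'}$ is a unit times $dt+F\,d\chi$ with $F\in O$. Lemma 5.1 gives type (II) with $\rho=0$.
- It is not a unit, and $s=1$. Then $\vartheta=dt+\rho't\,du/u$ with $\rho'\tau=0$. This gives type (II) in the coordinates $(u,t-\tau)$. Condition (5.1) holds by (3.1). ∎

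Call a satellite divisor $E$ *clean for $H$* if $X_{H\cup\{E\}}$ is smooth at every point of $E$ other than its two non-free points.

**Corollary 5.3.** *Let $E_0\in H$, and let $X_{H'}$ be the normalized Nash blowup of $X_H$. If $E$ is clean for $H$, then $E$ is clean for $H'$. Moreover, let $y\in E\subset X_{H\cup\{E\}}$ be a closed point other than the two non-free points. Then every point of $X_{H'\cup\{E\}}$ over $y$ is étale locally toric.*

*Proof.* Put $Z=X_{H\cup\{E\}}$. Choose regular parameters $\chi,w$ at $y$ with $E=\{\chi=0\}$. We claim that $J(X_H)O_{Z,y}$ is isomorphic to the ideal $(\chi,w^r)$ for some $r\ge0$.

If $E\in H$, then $X_H=Z$ is smooth at $y$, and $r=0$.

If $E\notin H$ and no member of $H$ lies over a free point of $E$, the claim is Proposition 5.2(2).

In the remaining case, $E\notin H$ and some member of $H$ lies over a free point $y_1$ of $E$. The local ring of $Z$ at the corresponding point of $E$ is regular and strictly dominates $O_{y_1}$. So it dominates a point of the blowup of $y_1$, namely the point on the strict transform of $E$. Hence $L_1(y_1)\subset L_1^H$, and $\deg L_1^H\ge0$. Lemma 3.3 gives the claim with $r=0$.

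The model $X_{H'\cup\{E\}}$ is the normalized blowup of $J(X_H)O_Z$. For $r\ge1$, the blowup of $(\chi,w^r)$ has two charts. One is smooth and contains the strict transform of $E$. The other has equation $\chi z=w^r$. Both assertions follow. ∎

## 6. Proof of the theorem

Suppose $(R_n)$ is a Nash chain, and put $R_\infty=\bigcup R_n$. By (Toric), no $R_n$ is étale locally toric.

Apply Lemma 2.1 to a resolution of $\operatorname{Spec}R_0$ and to its successive point blowups. We obtain smooth points $P_0,P_1,P_2,\dots$, each on the exceptional curve of the preceding one. Each $O_{P_j}$ is dominated by $R_n$ for large $n$.

Put $S=O_{P_0}$, and renumber the chain so that $R_0$ dominates $O_{P_1}$. Then $R_0$ is a local ring of a model $X_{H_0}$ with $E_0\in H_0$. Let $X_{H_n}$ be its $n$-th normalized Nash blowup. Then $R_n$ is the local ring of $X_{H_n}$ dominated by $R_\infty$. For fixed $n$ and large $j$, no member of $H_n$ lies over $P_j$, so $O_{P_j}$ dominates $R_n$.

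**Case 1: $P_j$ is free for all $j\ge j_0$.** Let $u$ be a local equation of the exceptional curve at $P_{j_0}$. It is also a local equation of the exceptional curve at every later $P_j$. Choose $n_0$ with $u\in R_{n_0}$. Then choose $j\ge j_0$ such that $O_{P_j}$ dominates $R_{n_0}$. Let $v$ be the divisor through $P_j$.

Suppose $O_{P_j}$ dominates $R_n$, with $n\ge n_0$. Then $O_{P_j}$ is a local ring of $X_{H_n\cup\{v\}}$. Since $R_n$ is singular, $v\notin H_n$. Since $u\in R_n$ and $v(u)=1$, we have $\deg L_1^{H_n}\ge0$. By Lemma 3.3, $J(R_n)O_{P_j}$ is principal, so $O_{P_j}$ dominates $R_{n+1}$.

By induction, $O_{P_j}$ contains $R_\infty$. But $R_\infty$ contains the strictly larger ring $O_{P_{j+1}}$, a contradiction.

**Case 2: infinitely many $P_j$ are free and infinitely many are satellite.** Choose $j$ such that $P_j$ is satellite, $P_{j+1}$ is free, and no member of $H_0$ lies over $P_j$. The exceptional curve $E$ of $P_j$ is clean for $H_0$. By Corollary 5.3, it is clean for every $H_n$.

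The ring $R_0$ does not dominate $O_{P_{j+1}}$. Let $n$ be largest such that $R_n$ does not dominate it. Let $y$ be the point of $X_{H_n\cup\{E\}}$ dominated by $R_\infty$. Its local ring dominates $O_{P_{j+1}}$, so it differs from $R_n$. Hence $y$ lies on $E$, over the free point $P_{j+1}$.

Since $R_{n+1}$ dominates $O_{P_{j+1}}$, it is a local ring of $X_{H_{n+1}\cup\{E\}}$ over $y$. By Corollary 5.3 it is étale locally toric, a contradiction.

**Case 3: $P_j$ is satellite for all $j\ge j_0$.** Choose $j\ge j_0$ such that no member of $H_0$ lies over $P_j$. Let $\mathcal E$ be the set of divisors obtained from $P_j$ by blowing up only satellite points. Each member of $\mathcal E$ is clean for $H_0$, and hence for every $H_n$.

Choose $n$ such that $R_n$ dominates $O_{P_j}$. Each member of $H_n$ lying over $P_j$ either belongs to $\mathcal E$ or lies over a free point of a member of $\mathcal E$. Blow up $P_j$ and further satellite points until these finitely many members of $\mathcal E$ have appeared. We obtain a smooth model $Y$ whose fibre $\Gamma$ over $P_j$ is a chain of curves in $\mathcal E$.

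Let $Z$ be the closure of the generic point in $X_{H_n}\times_S Y$. No member of $H_n$ lies over a satellite point of $\Gamma$, so $Z\to Y$ is an isomorphism over those points. Over a free point of a component $E$ of $\Gamma$, the model $Z$ agrees with $X_{H_n\cup\{E\}}$. By cleanness, $Z$ is smooth along the strict transform $\Gamma'$ of $\Gamma$, and $\Gamma'$ is again a chain of smooth rational curves.

Let $F$ be the fibre of $Z\to X_{H_n}$ over the point of $R_n$. It is connected. Since $R_n$ dominates $O_{P_j}$, its support embeds in $\Gamma$.

If $F$ is a point, then $R_n$ is the local ring of $Z$ there. This point lies over the point of $Y$ dominated by $R_\infty$, which is satellite. So $R_n$ is regular, a contradiction.

Otherwise $F$ is a subchain of $\Gamma'$, and $Z$ resolves $R_n$. Contracting $(-1)$-curves preserves chains, so the exceptional locus of the minimal resolution is a chain. By (Chain), $R_n$ is étale locally toric, again a contradiction.

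There is therefore no Nash chain, and the theorem follows. ∎
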